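\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\uk}{\underline\kappa}
\newcommand{\fin}{f^{\rm in}}

\begin{document}

\title[Static solutions for the Einstein--Vlasov system]{Variational characterization and nonlinear stability of static solutions for the spherically symmetric Einstein--Vlasov system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper deals with the variational characterization, uniqueness and nonlinear stability of isotropic static solutions of the spherically symmetric Einstein--Vlasov system. We consider one-parameter families that include the King models and the polytropes of index $0<k<3/2$, up to the first critical point of the ADM mass. First, we show that under a bound on $2m/r$ these solutions are the unique maximizers of the particle number--Casimir functional at fixed mass, globally for small mass and locally otherwise. Next, we prove for every classical solution that the number of particles in a ball is controlled by the mass of the ball, uniformly in time. Finally, we combine the two results to prove nonlinear stability under spherically symmetric perturbations on the whole interval of existence. No bound on $2m/r$ is assumed at positive times.
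\end{abstract}

\maketitle

{\small{\bf Keywords:} Einstein--Vlasov system; Static solutions; Variational methods; Uniqueness of maximizers; Nonlinear stability.

{\bf 2020 MSC} Primary: 35Q83; Secondary: 83C05, 35B35, 35A02.}

\section{Introduction and Main results}\label{sec1}

We study the spherically symmetric, asymptotically flat Einstein--Vlasov system
\begin{equation}\label{EV}
\begin{cases}
\partial_tf+e^{\mu-\lambda}\dfrac{v}{\vv}\cdot\nabla_xf-\big(\lambda_tw+e^{\mu-\lambda}\mu_r\vv\big)\dfrac xr\cdot\nabla_vf=0,\\[2mm]
e^{-2\lambda}=1-\dfrac{2m}{r},\qquad \mu_r=e^{2\lambda}\Big(\dfrac m{r^2}+4\pi rp\Big),\qquad \mu(t,\infty)=0.
\end{cases}
\end{equation}
Here $x,v\in\R^3$, $r=|x|$, $w=x\cdot v/r$ and $\vv=\sqrt{1+|v|^2}$. The density $f(t,x,v)\ge0$ is invariant under simultaneous rotations of $x$ and $v$. With $L=|x\times v|$, its moments are
\[
\rho=\int\vv f\,dv,\quad j=\int wf\,dv,\quad p=\int\frac{w^2}{\vv}f\,dv,\quad q=\int\frac{L^2}{r^2\vv}f\,dv,
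\]
and $m(t,r)=\int_{|x|\le r}\rho\,dx$. The system describes a collisionless gas, such as a star cluster, in the metric $-e^{2\mu}dt^2+e^{2\lambda}dr^2+r^2d\Omega^2$ that it generates.

By a \emph{classical solution} on $[0,T)$ we mean a $C^1$ solution with $2m<r$ for $r>0$, whose support is bounded on compact time intervals. Rein and Rendall \cite{RR} proved that every nonnegative, spherically symmetric $\fin\in C^1_c(\R^6)$ with $2m<r$ launches a unique maximal classical solution, and that small solutions are global and disperse. Classical solutions also satisfy
\begin{equation}\label{lt}
\lambda_t=-4\pi re^{\lambda+\mu}j .
\end{equation}
For large data a first singularity, if there is one, must occur at the center \cite{RRS}. The survey \cite{A11} gives further information on the Cauchy problem.

The stability of static solutions has been discussed since the work of Zel'dovich and Podurets \cite{ZP} and of Ipser and Thorne \cite{IT,Ip}. Had\v zi\'c and Rein \cite{HR1,HR2} proved linear stability for small central redshift. Had\v zi\'c, Lin and Rein \cite{HLR} proved linear instability for large redshift. Using the turning point principle of \cite{HL}, they also obtained linear stability of isotropic families up to the first maximum of the mass. Numerical studies can be found in \cite{AR,GSR}.

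For the Newtonian Vlasov--Poisson system, nonlinear stability was established by variational methods; see Guo and Rein \cite{GR} and Lemou, M\'ehats and Rapha\"el \cite{LMR}. Wolansky \cite{Wo} proposed a variational principle for \eqref{EV}, but Andr\'easson and Kunze \cite{AK1} found serious gaps in the argument. In \cite{AK2} they solved the Euler--Lagrange equation, and left open whether static solutions are extremizers of a variational problem. The nonlinear stability of nontrivial static solutions is presented as an open problem in Rein's review \cite{Re}, and we know of no later proof for any such solution.

In this paper we answer the first question affirmatively. We also prove nonlinear stability up to the first turning point of the mass, for as long as the perturbed solution exists.

\subsection{Main results}

Throughout, $\phi:\R\to[0,\infty)$ is a continuous function such that
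\begin{itemize}
\item[$(\mathbf{H_1}).$] $\phi=0$ on $(-\infty,0]$, and $\phi$ is strictly increasing and unbounded on $[0,\infty)$;
\item[$(\mathbf{H_2}).$] $\eta^{-k}\phi(\eta)$ has a finite positive limit as $\eta\to0_+$, for some $k\in(0,\frac32)$.
\end{itemize}
The polytropes $\phi(\eta)=\eta_+^k$ and the King model $\phi(\eta)=(e^\eta-1)_+$ are the standard examples. Put
\[
g(z)=\int\vv\,\phi(1-e^{-z}\vv)\,dv,\qquad h(z)=\frac13\int\frac{|v|^2}{\vv}\,\phi(1-e^{-z}\vv)\,dv .
\]
By \cite{RaR}, for each $\kappa>0$ the problem
\begin{equation}\label{TOV}
z'=-\frac{m+4\pi r^3h(z)}{r(r-2m)},\qquad m'=4\pi r^2g(z),\qquad z(0)=\kappa,\quad m(0)=0
\end{equation}
has a unique solution $(z_\kappa,m_\kappa)$ on $[0,\infty)$, and the strictly decreasing function $z_\kappa$ vanishes at a finite radius $R_\kappa$. Then
\[
f_\kappa(x,v)=\phi\big(1-e^{-z_\kappa(r)}\vv\big)
\]
is a compactly supported static solution of \eqref{EV} with $\mu=z_\kappa(\infty)-z_\kappa$. The Vlasov equation holds in the sense that $f_\kappa$ is constant along characteristics. The redshift from the center to the surface is $e^\kappa-1$, and Buchdahl's inequality \cite{Bu,A08} gives $2m_\kappa/r\le8/9$. We write $M(\kappa)=m_\kappa(\infty)$ and define the first turning point by
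\[
\kappa_*=\sup\{\kappa>0\mid M'>0\text{ on }(0,\kappa)\}.
\]
We shall see that $M$ is $C^1$, that $M(0_+)=0$ and that $\kappa_*>0$.

For a measurable, spherically symmetric $f\ge0$ on $\R^6$, define $\rho_f$, $m_f$ and $\lambda_f$ as above. Let $\mathcal X$ be the set of those $f$ for which
\[
\cM(f):=\iint\vv f\,dvdx<\infty,\qquad \Gamma(f):=\sup_{r>0}\frac{2m_f(r)}{r}<1 .
\]
Let $\Phi(f)=\int_0^f\phi^{-1}(\tau)\,d\tau$ and $\chi(f)=f-\Phi(f)$. Up to sign and normalization, the particle number--Casimir functional of \cite{Wo,AK2} is
\[
\cC(f)=\iint e^{\lambda_f}\chi(f)\,dvdx\in[-\infty,\infty),\qquad f\in\mathcal X .
\]
We fix an arbitrary $\gamma\in[\frac89,1)$ and maximize $\cC$ over
\[
\mathcal A_\kappa=\{f\in\mathcal X\mid \cM(f)=M(\kappa),\ \Gamma(f)\le\gamma\}.
\]
Our first result identifies the maximizers.

\begin{theorem}\label{thmU}
Assume $(\mathbf{H_1})$ and $(\mathbf{H_2})$.
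\begin{itemize}
\item[(i)] There is $\kappa_0\in(0,\kappa_*)$ such that, for every $\kappa\in(0,\kappa_0)$, the static solution $f_\kappa$ is the unique maximizer of $\cC$ over $\mathcal A_\kappa$.
\item[(ii)] For every $\kappa\in(0,\kappa_*)$ there is $\delta_0>0$ such that $f_\kappa$ is the unique maximizer of $\cC$ over $\{f\in\mathcal A_\kappa\mid m_f\le m_\kappa+\delta_0\}$.
\end{itemize}
\end{theorem}

\begin{remark}\label{rem-throat}
Some restriction such as $\Gamma(f)\le\gamma$ is necessary, even locally. Modify $f_\kappa$ in a small ball $\{r\le2r_0\}$ so that $2m_f=(1-\ep)r$ on $[r_0,2r_0]$. This can be done with momenta bounded independently of $\ep$, and with values of $f$ so small that $\chi(f)\ge f/2$. It costs a mass $O(r_0)$, which can be removed elsewhere, and it gives $\cC(f)\ge c(r_0)\ep^{-1/2}$. Thus a nearly trapped region can hold many particles and almost no mass.
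\end{remark}

To state our main result we introduce the distance
\[
d(f,\tilde f)=\iint\big(\vv|f-\tilde f|+|\Phi(f)-\Phi(\tilde f)|\big)\,dvdx .
\]

\begin{theorem}\label{thmS}
Assume $(\mathbf{H_1})$ and $(\mathbf{H_2})$, and let $\kappa\in(0,\kappa_*)$. For every $\ep>0$ there is $\delta>0$ with the following property. If $f$ is a classical solution of \eqref{EV} on $[0,T)$, $0<T\le\infty$, whose initial datum satisfies
\[
\Gamma(\fin)\le\gamma,\qquad d(\fin,f_\kappa)\le\delta,
\]
then for all $t\in[0,T)$
\begin{equation}\label{stab}
d(f(t),f_\kappa)\le\ep,\qquad \sup_{r>0}|m(t,r)-m_\kappa(r)|\le C\,d(\fin,f_\kappa)^{1/2}.
\end{equation}
The constant $C$ depends only on $\phi$, $\kappa$ and $\gamma$.
\end{theorem}

\begin{remark}
The condition on $\Gamma$ concerns the initial datum only. If $\gamma>8/9$, both hypotheses hold for all data that are supported in a fixed ball and uniformly close to $f_\kappa$. The perturbation need not preserve the mass or any Casimir, and $f_\kappa$ need not be nearly Newtonian.
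\end{remark}

\begin{remark}
We do not prove that the perturbed solution is global. The theorem holds on the maximal interval of existence, with $\delta$ and $C$ independent of its length. It does not exclude the collapse of a small amount of matter at the center. We make no claim for $\kappa\ge\kappa_*$.
\end{remark}

Our plan comes from the work of Cao, Lai and Qin \cite{CLQ} on traveling waves of the generalized surface quasi-geostrophic equation. They maximize an energy--Casimir functional under a side condition that the flow does not preserve, and derive uniqueness from the non-degeneracy of a limiting problem. They then show that the same function is the only maximizer in a class that the flow does preserve, and stability follows.

Here the side condition is $\Gamma\le\gamma$, and the limiting problem is the Lane--Emden equation. We continue its non-degeneracy up to $\kappa_*$ and exploit it through the classical method of fields of extremals (see \cite{GH}). For fluid stars, the link between extremality and turning points goes back to \cite{HTWW}. The main difficulty is to find a class that contains the perturbed solutions for all time. The conservation of $\cM$ and $\cC$ does not rule out the configurations of Remark \ref{rem-throat}.

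\subsection{An a priori bound for arbitrary data}

The next theorem overcomes this difficulty. It involves no smallness assumption.

\begin{theorem}\label{thmA}
Let $f$ be a classical solution of \eqref{EV} on $[0,T)$, and let $K_0=5\cdot10^6/(1-\Gamma(\fin))$. Then for all $t\in[0,T)$ and $r>0$,
\begin{gather}
\int_{|x|\le r}e^{2\lambda}(\rho+j)\,dx\le K_0\,m(t,r),\label{red}\\
\int_{|x|\le r}\int e^{\lambda}\sqrt{1+\frac{L^2}{|x|^2}}\;f\,dvdx\le\sqrt{2K_0}\;m(t,r).\label{bek}
\end{gather}
\end{theorem}

The left side of \eqref{red} is the energy associated with an ingoing null vector field of the type used in the red-shift estimate of Dafermos and Rodnianski \cite{DR} for linear waves on a black hole. In our setting there is no background metric, and the regions where $2m/r$ is close to $1$ are not known in advance. We deal with them by a maximum principle. Inequality \eqref{bek} resembles Bekenstein's bound \cite{Be}, with angular momentum in place of entropy.

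One consequence is a dynamical version of Buchdahl's inequality: a solution for which $2m/r$ has come too close to $1$ never returns to a moderate state.

\begin{corollary}\label{corB}
If a classical solution satisfies $\Gamma(f(t_1))\le\gamma$ and $\Gamma(f(t_2))\le\gamma$, then $2\lambda(t,r)\le5\cdot10^6/(1-\gamma)$ for all $t\in[t_1,t_2]$ and $r>0$.
\end{corollary}

The rest of the paper has three sections. In Section \ref{sec2} we study the limiting problem and prove non-degeneracy for $\kappa<\kappa_*$. Section \ref{sec3} contains a coercivity estimate for $\cC$ and the proof of Theorem \ref{thmU}. In Section \ref{sec4} we first prove Theorem \ref{thmA}, independently of Sections \ref{sec2} and \ref{sec3}, and then deduce Theorem \ref{thmS}.

\section{Non-degeneracy of the static solutions}\label{sec2}

In this section we show that $m_\kappa(r)$ is strictly increasing in $\kappa\in(0,\kappa_*)$ for every $r>0$. A dot denotes the derivative with respect to the parameter of the family. We set
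\[
n=k+\tfrac32\in(\tfrac32,3),\qquad \Phi^*(\eta)=\int_0^\eta\phi(\tau)\,d\tau,\qquad \Pi(b)=\int\Phi^*(1-b\vv)\,dv\quad(b>0).
\]

\subsection{The limiting problem}

We begin with two elementary lemmas.

\begin{lemma}\label{lem-gh}
The functions $g$ and $h$ belong to $C^1(\R)$ and vanish on $(-\infty,0]$. We have $g'>0$ on $(0,\infty)$, $0\le h\le g/3$, and
\begin{equation}\label{Pi}
\Pi(e^{-z})=e^{-z}h(z),\qquad \Pi'(e^{-z})=-g(z),\qquad h'=g+h .
\end{equation}
Moreover, $g(z)\sim c_0z^n$ and $g'(z)\sim nc_0z^{n-1}$ as $z\to0_+$, for some $c_0>0$.
\end{lemma}

\begin{proof}
For $z>0$, the substitution $\eta=1-e^{-z}\vv$ and differentiation give
\begin{align*}
g(z)&=4\pi e^{3z}\int_0^{1-e^{-z}}\phi(\eta)(1-\eta)^2\big(e^{2z}(1-\eta)^2-1\big)^{1/2}d\eta,\\
g'(z)&=3g(z)+4\pi e^{5z}\int_0^{1-e^{-z}}\phi(\eta)(1-\eta)^4\big(e^{2z}(1-\eta)^2-1\big)^{-1/2}d\eta .
\end{align*}
Put $\eta=(1-e^{-z})\tau$, so that $e^z(1-\eta)=1+(e^z-1)(1-\tau)$. By dominated convergence and $(\mathbf{H_2})$, $g'$ is continuous and positive for $z>0$, and $z^{-k-1/2}g'(z)$ has a positive limit at $0$. This proves the claims on $g$.

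The first identity in \eqref{Pi} follows from $\int F\,dv=-\frac13\int v\cdot\nabla F\,dv$, and the second from differentiation under the integral. Together they imply the third. The bound $h\le g/3$ is clear.
\end{proof}

\begin{lemma}\label{lem-dep}
The functions $z_\kappa(r)$ and $m_\kappa(r)$ are $C^1$ in $(\kappa,r)$, with $\dot z_\kappa(0)=1$ and
\begin{equation}\label{mdot}
\dot m_\kappa(r)=\int_0^r4\pi\xi^2g'(z_\kappa)\dot z_\kappa\,d\xi .
\end{equation}
The pair $(\dot z_\kappa,\dot m_\kappa)$ solves a homogeneous linear system with continuous coefficients on $(0,\infty)$. For each compact $I\subset(0,\infty)$ there are $\bar R\ge1$ and $c>0$ such that $z_\kappa(r)\le-c$ for $\kappa\in I$ and $r\ge\bar R$. Finally, $M\in C^1$ and $\dot m_\kappa(r)=M'(\kappa)$ for $r\ge R_\kappa$.
\end{lemma}

\begin{proof}
Write \eqref{TOV} as $z=\kappa-\mathcal T(z)$, where
\[
\mathcal T(z)(r)=\int_0^r\frac{m(\xi)/\xi^2+4\pi\xi h(z)}{1-2m(\xi)/\xi}\,d\xi,\qquad m(r)=\int_0^r4\pi\xi^2g(z)\,d\xi .
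\]
On a given ball of $C([0,r_0])$, with $r_0$ small, $\mathcal T$ is $C^1$, and both $\mathcal T$ and its derivative are $O(r_0^2)$. Hence the fixed point is a $C^1$ function of $\kappa$. For $r\ge r_0$, \eqref{TOV} is a regular system with a $C^1$ right side. This gives the first two assertions.

Since $z_\kappa(R_\kappa+1)<0$, the third follows from continuity in $\kappa$, monotonicity in $r$ and compactness. Then $M(\kappa)=m_\kappa(\bar R)$ on $I$, and the last assertion follows from \eqref{mdot}.
\end{proof}

The limiting problem as $\kappa\to0$ is the Lane--Emden system
\begin{equation}\label{LE}
\theta'=-\frac{\mathfrak m}{\xi^2},\qquad \mathfrak m'=4\pi c_0\xi^2\theta_+^n,\qquad\theta(0)=\beta,\quad\mathfrak m(0)=0 .
\end{equation}
As $n<5$, its solution $(\theta_\beta,\mathfrak m_\beta)$ satisfies $\theta_1(\xi_1)<0$ for some $\xi_1$ (see \cite{Ch}). By scaling,
\[
\mathfrak m_\beta(\xi)=\beta^{(3-n)/2}\,\mathfrak m_1\big(\beta^{(n-1)/2}\xi\big).
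\]
Since $1<n<3$, we obtain the non-degeneracy
\begin{equation}\label{LEnd}
\partial_\beta\mathfrak m_\beta(\xi)>0\qquad\text{for all }\xi>0 .
\end{equation}

\begin{lemma}\label{lem-small}
If $\kappa>0$ is small, then $\dot m_\kappa>0$ on $(0,\infty)$. In particular $\kappa_*>0$. Moreover, $M(0_+)=0$.
\end{lemma}

\begin{proof}
Let $\alpha=\kappa^{(n-1)/2}$. For $\beta$ near $1$, write $z_{\beta\kappa}(r)=\kappa\theta(\alpha r)$ and $m_{\beta\kappa}(r)=\kappa\alpha^{-1}\mathfrak m(\alpha r)$. Then $\theta(0)=\beta$ and
\[
\theta'=-\frac{\mathfrak m+4\pi\xi^3\kappa^{-n}h(\kappa\theta)}{\xi(\xi-2\kappa\mathfrak m)},\qquad\mathfrak m'=4\pi\xi^2\kappa^{-n}g(\kappa\theta).
\]
By Lemma \ref{lem-gh}, $\kappa^{-n}g(\kappa\theta)\to c_0\theta_+^n$ and $\kappa^{-n}h(\kappa\theta)\to0$ in $C^1_{loc}(\R)$, as functions of $\theta$. The contraction in the preceding proof is therefore uniform in $\kappa$, and it converges in $C^1$ to the one for \eqref{LE}. Together with continuous dependence away from $\xi=0$, this shows that $\theta$, $\mathfrak m$, $\partial_\beta\theta$ and $\partial_\beta\mathfrak m$, taken at $\beta=1$, converge uniformly on $[0,\xi_1]$ to their counterparts for \eqref{LE}.

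Choose $\xi_0>0$ such that the limits of $\theta$ and $\partial_\beta\theta$ are positive on $[0,\xi_0]$. For small $\kappa$, we get $\partial_\beta\mathfrak m>0$ on $(0,\xi_0]$ from \eqref{mdot}, and on $[\xi_0,\xi_1]$ from \eqref{LEnd}. Also $\theta(\xi_1)<0$, so $\mathfrak m$ and $\partial_\beta\mathfrak m$ are constant beyond $\xi_1$. Thus $\dot m_\kappa>0$ on $(0,\infty)$ and $M(\kappa)=O(\kappa^{(3-n)/2})$.
\end{proof}

\subsection{Continuation up to the first turning point}

\begin{proposition}\label{prop-nd}
For every compact $I\subset(0,\kappa_*)$ there are $c,C>0$ such that
\begin{equation}\label{nd}
c\min\{r,1\}^3\le\dot m_\kappa(r)\le C\min\{r,1\}^3,\qquad\kappa\in I,\ r>0 .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{mdot}, $r^{-3}\dot m_\kappa(r)\to\frac{4\pi}3g'(\kappa)>0$ as $r\to0$, uniformly on $I$. For $r\ge\bar R$ we have $\dot m_\kappa(r)=M'(\kappa)>0$. Hence the set $P$ of those $\kappa\in(0,\kappa_*)$ for which $\dot m_\kappa>0$ on $(0,\infty)$ is open, and it suffices to show that $P=(0,\kappa_*)$. By Lemma \ref{lem-small}, $P$ is not empty.

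Let $\kappa\in(0,\kappa_*)$ be a limit point of $P$, so that $\dot m_\kappa\ge0$. Suppose that $\dot m_\kappa(r_0)=0$ for some $r_0>0$. Then $r_0<R_\kappa$, because $M'(\kappa)>0$. At this minimum point we have $0=\partial_r\dot m_\kappa=4\pi r_0^2g'(z_\kappa)\dot z_\kappa$, and so $\dot z_\kappa(r_0)=0$. The linear system now forces $\dot z_\kappa\equiv0$ on $(0,\infty)$, which contradicts $\dot z_\kappa(0)=1$. Thus $P$ is also closed in $(0,\kappa_*)$.
\end{proof}

\section{Uniqueness of maximizers}\label{sec3}

By Proposition \ref{prop-nd}, the graphs of the functions $m_s$, $0<s<\kappa_*$, foliate an open subset $\mathcal O$ of the $(r,m)$-plane. More precisely, $(r,s)\mapsto(r,m_s(r))$ is a $C^1$ diffeomorphism from $(0,\infty)\times(0,\kappa_*)$ onto $\mathcal O$. At each radius, we shall compare a given $f$ with the static solution that encloses the same mass.

\subsection{Comparison with the static solutions}

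For $f\ge0$ and $\eta\in\R$, let
\[
Y(f,\eta)=\Phi(f)+\Phi^*(\eta)-\eta f .
\]
By Young's inequality $Y\ge0$, with equality exactly when $f=\phi(\eta)$. For every $b>0$,
\begin{equation}\label{young}
\chi(f)=b\vv f+\Phi^*(1-b\vv)-Y(f,1-b\vv).
\end{equation}
Write $\lambda_s=\lambda_{f_s}$. By \eqref{young} and \eqref{Pi},
\begin{equation}\label{Ns}
N_s(r):=\int_{|x|\le r}\int e^{\lambda_s}\chi(f_s)\,dvdx=\int_0^r4\pi\xi^2e^{\lambda_s-z_s}(g+h)(z_s)\,d\xi .
\end{equation}
Define $W\in C^1(\mathcal O)$ by $W(r,m_s(r))=N_s(r)$.

\begin{lemma}\label{lem-W}
We have $0\le W(r,m)\le4m$ in $\mathcal O$. At the point $(r,m_s(r))$,
\[
\partial_mW=e^{\lambda_s-z_s},\qquad\partial_rW=4\pi r^2e^{\lambda_s-z_s}h(z_s).
\]
\end{lemma}

\begin{proof}
The bound follows from \eqref{Ns}, since $e^{\lambda_s}\le3$, $h\le g/3$, and $z_s>0$ where the integrand is nonzero.

Let $B=e^{\lambda_s-z_s}$. From \eqref{TOV} we find $\partial_rB=4\pi re^{2\lambda_s}(g+h)B$. We also have $\dot\lambda_s=e^{2\lambda_s}\dot m_s/r$ and, by \eqref{Pi}, $(e^{-z}(g+h))'=e^{-z}g'$. Therefore
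\[
\partial_r\dot N_s=4\pi r^2B\big(g'\dot z_s+(g+h)\dot\lambda_s\big)=B\,\partial_r\dot m_s+\dot m_s\,\partial_rB .
\]
Integrating from $0$ gives $\dot N_s=B\dot m_s$, that is, $\partial_mW=B$. It follows that $\partial_rW=\partial_rN_s-B\partial_rm_s=4\pi r^2Bh$.
\end{proof}

In the rest of this subsection we fix $0<\kappa_1<\kappa_2<\kappa_*$ and consider
\begin{equation}\label{setting}
f\in\mathcal X\quad\text{with}\quad\cM(f)=M(\kappa)\quad\text{for some }\kappa\in(0,\kappa_1].
\end{equation}
Since $M(\kappa)<M(\kappa_2)$, the radius
\[
r_f=\max\{r\ge0\mid m_f(r)\ge m_{\kappa_2}(r)\}
\]
is finite. Set $m_0=z_0=0$. For positive $r\ge r_f$, define $s(r)\in[0,\kappa_2]$, $z_f$ and $\eta_f$ by
\[
m_f(r)=m_{s(r)}(r),\qquad z_f(r)=z_{s(r)}(r),\qquad\eta_f(x,v)=1-e^{-z_f(r)}\vv .
\]
Then $s(r)\to\kappa$ as $r\to\infty$, and $s(r_f)=\kappa_2$ if $r_f>0$. We measure the deviation of $f$ from the static solutions by
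\[
X(f)=\int_{|x|>r_f}\int e^{\lambda_f}Y(f,\eta_f)\,dvdx\in[0,\infty].
\]

\begin{lemma}\label{lem-id}
Under \eqref{setting},
\begin{equation}\label{id}
\cC(f_\kappa)-\cC(f)=X(f)+N_{\kappa_2}(r_f)-\int_{|x|\le r_f}\int e^{\lambda_f}\chi(f)\,dvdx .
\end{equation}
\end{lemma}

\begin{proof}
On the interval where $r>r_f$ and $m_f(r)>0$, the function $W(r,m_f(r))$ is locally absolutely continuous, and $\lambda_f(r)=\lambda_{s(r)}(r)$. By Lemma \ref{lem-W}, \eqref{young} and \eqref{Pi},
\[
\frac d{dr}W(r,m_f(r))=4\pi r^2e^{\lambda_f-z_f}\big(h(z_f)+\rho_f\big)=4\pi r^2e^{\lambda_f}\int\big(\chi(f)+Y(f,\eta_f)\big)dv .
\]
We integrate over this interval. At infinity, $W(r,m_f(r))=N_{s(r)}(r)$ tends to $\cC(f_\kappa)$. If $r_f>0$, the value at the left endpoint is $N_{\kappa_2}(r_f)$. If $r_f=0$, then $m_f$ tends to $0$ at the left endpoint, and so does $W$ by Lemma \ref{lem-W}. Where $m_f=0$, both $f$ and $Y(f,\eta_f)$ vanish almost everywhere. This proves \eqref{id}.
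\end{proof}

The next lemma uses the non-degeneracy to control the variation of $s$.

\begin{lemma}\label{lem-label}
Assume \eqref{setting} and let $\uk\in(0,\kappa_1]$. There is $C$, depending only on $\phi$, $\uk$ and $\kappa_2$, such that for all $a\in(0,1]$ with $a\ge r_f$ and all $r\ge a$,
\begin{equation}\label{label}
\big|\max\{s(r),\uk\}-\max\{\kappa,\uk\}\big|^2\le Ca^{-3}X(f).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $X(f)<\infty$. Let $y(r)=\int Y(f,\eta_f)\,dv$, $b=e^{-z_f(r)}$ and $t_0=e^{-\kappa_2}/2$. Then $b\ge2t_0$, and $\Pi''$ is bounded on $[t_0,\infty)$ by Lemma \ref{lem-gh}. For $|t|\le t_0$ we use \eqref{young} with $b$ and with $b+t$, and find
\[
y=\Pi(b)+b\rho_f-\int\chi(f)\,dv\ge\Pi(b)-\Pi(b+t)-t\rho_f\ge t\big(g(z_f)-\rho_f\big)-Ct^2 .
\]
Consequently
\begin{equation}\label{rho}
|\rho_f-g(z_f)|\le y/t+Ct\qquad\text{for }0<t\le t_0 .
\end{equation}
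Let $\bar R$ be given by Lemma \ref{lem-dep} for $I=[\uk,\kappa_2]$. If $r\ge\bar R$ and $s(r)\ge\uk$, then $g(z_f)=0$ and $\eta_f\le-c\vv$. In this case $|\rho_f-g(z_f)|=\rho_f\le Cy$.

The function $\bar s=\max\{s,\uk\}$ is locally absolutely continuous. Almost everywhere on $\{s>\uk\}$, differentiation of $m_f(r)=m_{s(r)}(r)$ gives
\[
\dot m_{s(r)}(r)\,\bar s'(r)=4\pi r^2\big(\rho_f-g(z_f)\big),
\]
and $\bar s'=0$ almost everywhere else. Let $0<\tau\le t_0$. From \eqref{nd}, and \eqref{rho} with $t=\tau a/r$, we obtain
\[
\int_a^\infty|\bar s'|\,dr\le C\int_a^{\bar R}\Big(\frac{y}{\tau a}+\frac{\tau a}{r^2}\Big)dr+C\int_{\bar R}^\infty r^2y\,dr\le C\Big(\frac{X(f)}{\tau a^3}+\tau\Big).
\]
The left side is at least $\Delta=|\bar s(r)-\bar s(\infty)|$, and $\Delta\le\kappa_2$. If $\Delta>0$, we take $\tau$ to be a small fixed multiple of $\Delta$ and get \eqref{label}.
\end{proof}

It remains to estimate the last term in \eqref{id}. Given $\Lambda>0$ and $\sigma\ge0$, let $\mathcal B(\Lambda,\sigma)$ be the set of $f\in\mathcal X$ such that
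\begin{equation}\label{class}
\int_{|x|\le r}\int e^{\lambda_f}\chi(f)\,dvdx\le\ep\,m_f(r)+\Lambda\ep^{-3}r^2+\sigma\qquad\text{for all }r,\ep\in(0,1].
\end{equation}
We shall see that classes of this form contain both $\mathcal A_\kappa$ and the solutions in Theorem \ref{thmS}.

\begin{proposition}\label{prop-coer}
There are $r_*\in(0,1]$ and $c>0$, depending only on $\phi$, $\kappa_1$, $\kappa_2$ and $\Lambda$, with the following property. If $f\in\mathcal B(\Lambda,\sigma)$ satisfies \eqref{setting} and $r_f\le r_*$, then
\begin{equation}\label{coer}
c\,r_f^3\le X(f)\le2\big(\cC(f_\kappa)-\cC(f)+\sigma\big).
\end{equation}
\end{proposition}

\begin{proof}
If $r_f=0$, the claim follows from \eqref{id}. Suppose that $a:=r_f\in(0,1]$. Lemma \ref{lem-label} with $\uk=\kappa_1$ and $r=a$ gives $(\kappa_2-\kappa_1)^2\le Ca^{-3}X(f)$. This is the first inequality.

Let $b=e^{-\kappa_2}$. In what follows, $o(a^3)$ refers to $a\to0$ and is uniform in $f$. By \eqref{TOV} and \eqref{Ns},
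\[
m_f(a)=m_{\kappa_2}(a)=\tfrac{4\pi}3g(\kappa_2)a^3+o(a^3),\qquad N_{\kappa_2}(a)=\tfrac{4\pi}3b\,(g+h)(\kappa_2)a^3+o(a^3).
\]
For $a^2\le r\le a$ we have $2m_f(r)/r\le Ca$, so $e^{\lambda_f}\le1+Ca$ when $a$ is small. By \eqref{young} and \eqref{Pi},
\[
\int_{a^2<|x|\le a}\int e^{\lambda_f}\chi(f)\le(1+Ca)\Big(b\,m_f(a)+\tfrac{4\pi}3a^3b\,h(\kappa_2)\Big)=N_{\kappa_2}(a)+o(a^3).
\]
In the remaining ball we apply \eqref{class} with $r=a^2$ and $\ep=a^{1/4}$, which gives
\[
\int_{|x|\le a^2}\int e^{\lambda_f}\chi(f)\le(C+\Lambda)a^{13/4}+\sigma .
\]
Now \eqref{id} yields $\cC(f_\kappa)-\cC(f)+\sigma\ge X(f)-o(a^3)$. If $r_*$ is small, the error is at most $ca^3/2\le X(f)/2$.
\end{proof}

\subsection{Proof of the uniqueness}

\begin{lemma}\label{lem-AB}
There is $\Lambda$, depending only on $\phi$ and $\gamma$, such that every $f\in\mathcal X$ with $\Gamma(f)\le\gamma$ belongs to $\mathcal B(\Lambda,0)$.
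\end{lemma}

\begin{proof}
We have $e^{\lambda_f}\le(1-\gamma)^{-1/2}$ and $\Pi(b)\le\frac{4\pi}3\Phi^*(1)b^{-3}$. By \eqref{young} with $b=\ep\sqrt{1-\gamma}$, the left side of \eqref{class} is at most $\ep m_f(r)+C\ep^{-3}r^3$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thmU}:}
Fix $0<\kappa_1<\kappa_2<\kappa_*$. Let $r_*$ be given by Proposition \ref{prop-coer}, with $\Lambda$ from Lemma \ref{lem-AB}. Note that $f_\kappa\in\mathcal A_\kappa$, since $\gamma\ge8/9$.

Suppose that $\kappa\le\kappa_1$, $f\in\mathcal A_\kappa$, $r_f\le r_*$ and $\cC(f)\ge\cC(f_\kappa)$. Then \eqref{coer} gives $r_f=0$ and $X(f)=0$. Lemma \ref{lem-label} with $\uk=\kappa/2$ shows that $s\equiv\kappa$. Hence $f=\phi(\eta_f)=f_\kappa$ almost everywhere. So we only have to check that $r_f\le r_*$ for all competitors.

For (i), choose $\kappa_0\le\kappa_1$ so small that $M(\kappa_0)<m_{\kappa_2}(r_*)$. For (ii), take $\kappa_1=\kappa$ and
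\[
0<\delta_0<\inf_{r\ge r_*}\big(m_{\kappa_2}(r)-m_\kappa(r)\big),
\]
which is possible by \eqref{nd}. In both cases $m_f<m_{\kappa_2}$ on $[r_*,\infty)$, as required. \qed

\section{Nonlinear stability}\label{sec4}

In this section we prove Theorem \ref{thmA}, and we use it to keep the perturbed solutions in a class $\mathcal B(\Lambda,\sigma)$ with $\sigma$ small.

\subsection{A general estimate for classical solutions}

Let $f$ be any classical solution. We set $\nu=e^{\lambda+\mu}$ and $u=j/\rho$, with $u=0$ where $\rho=0$. The definitions and the Cauchy--Schwarz inequality give
\begin{equation}\label{mat}
|u|\le1,\qquad p\ge\rho u^2=uj,\qquad0\le q\le\rho-p .
\end{equation}
By \eqref{EV} and \eqref{lt},
\begin{equation}\label{met}
\lambda_r=e^{2\lambda}\Big(4\pi r\rho-\frac m{r^2}\Big),\qquad\nu_r=4\pi re^{2\lambda}(\rho+p)\nu,\qquad m_t=-4\pi r^2\nu e^{-2\lambda}j .
\end{equation}

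\begin{lemma}\label{lem-bal}
For $r>0$,
\begin{align}
\partial_t(r^2e^{2\lambda}\rho)+\partial_r(r^2\nu j)&=-2\nu e^{2\lambda}mj,\label{b1}\\
\partial_t(r^2e^{2\lambda}j)+\partial_r(r^2\nu p)&=\nu\big[rq-e^{2\lambda}m(\rho+p)\big],\label{b2}\\
\partial_t(r^2j)+\partial_r(r^2\nu e^{-2\lambda}p)&=\nu\big[re^{-2\lambda}q-m(\rho-p)-8\pi r^3(\rho p-j^2)\big].\label{b3}
\end{align}
\end{lemma}

\begin{proof}
The last identity in \eqref{met} gives $\partial_t(r^2\rho)+\partial_r(r^2\nu e^{-2\lambda}j)=0$. The left side of \eqref{b1} therefore equals $2\lambda_tr^2e^{2\lambda}\rho+2\lambda_rr^2\nu j$. Inserting \eqref{lt} and \eqref{met}, we get \eqref{b1}.

Multiplying the Vlasov equation by $w$ and integrating in $v$, we obtain
\[
j_t+2\lambda_tj+e^{\mu-\lambda}\Big(p_r+\frac{2p-q}r+\mu_r(\rho+p)\Big)=0 .
\]
We multiply this by $r^2e^{2\lambda}$ and use $r^2\mu_r(\rho+p)=e^{2\lambda}m(\rho+p)+r^2p\,\nu_r/\nu$. The result is \eqref{b2}.

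Finally, the left side of \eqref{b3} equals $e^{-2\lambda}$ times the left side of \eqref{b2}, plus
\[
-2\lambda_tr^2j-2\lambda_re^{-2\lambda}r^2\nu p=\nu\big[8\pi r^3(j^2-\rho p)+2mp\big].
\]
This proves \eqref{b3}.
\end{proof}

We introduce the following $C^1$ functions of $(t,r)$:
\begin{gather*}
Q=\int_0^r4\pi\xi^2\big[e^{2\lambda}(\rho+j)+4j\big]d\xi,\qquad U=\int_0^r4\pi\xi e^{2\lambda}\rho\,d\xi=\int_0^r\frac{m_r(\xi)}{\xi-2m(\xi)}\,d\xi,\\
Z=\int_0^re^{U(\xi)-U(r)}m_r(\xi)\,d\xi .
\end{gather*}
Here and below we omit $t$ from the notation when it is fixed. We want to bound $Q$. The corrector $Z$ lies between $0$ and $m$, and it decreases when matter falls inward. By \eqref{mat} and \eqref{met},
\begin{equation}\label{nuU}
\nu U_r\le\nu_r\le2\nu U_r .
\end{equation}
Let $D=\partial_t+\nu e^{-2\lambda}u\,\partial_r$, so that $Dm=0$. We use this operator only pointwise, so no regularity of $u$ is needed.

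\begin{lemma}\label{lem-D}
For every $R>0$ we have $DQ(R)\le\int_0^RS\,dr$, where the function $S$ satisfies
\begin{equation}\label{S}
S\le5\nu U_r\ \text{ everywhere},\qquad S\le-\tfrac5{12}(1+u)^2\nu U_r\ \text{ where }e^{-2\lambda}\le\tfrac16 .
\end{equation}
Moreover,
\begin{equation}\label{DZ}
DZ(R)=\int_0^Ru\,\zeta\,\nu U_r\,dr,\qquad\text{where }\ \zeta(r)=\frac1r\int_0^re^{U(\xi)-U(R)}m_r(\xi)\,d\xi .
\end{equation}
\end{lemma}

\begin{proof}
Add \eqref{b1}, \eqref{b2} and four times \eqref{b3}, and integrate over $(0,R)$. Since $u\rho=j$, we get
\[
DQ(R)=-4\pi R^2\big[\nu(1+4e^{-2\lambda})(p-uj)\big](R)+\int_0^RS\,dr,
\]
where
\[
S=4\pi\nu\big[r(1+4e^{-2\lambda})q-4m(\rho-p)-e^{2\lambda}m(\rho+p+2j)-32\pi r^3(\rho p-j^2)\big].
\]
By \eqref{mat}, the boundary term is nonpositive, $\rho p\ge j^2$, and $\rho+p+2j\ge\rho(1+u)^2$. Only the first term of $S$ can be positive, so $S\le20\pi\nu r\rho\le5\nu U_r$. If $e^{-2\lambda}\le1/6$, then $m\ge5r/12$ and $r(1+4e^{-2\lambda})\le4m$. The first two terms then have a nonpositive sum, and the third gives the second bound in \eqref{S}.

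Dividing \eqref{b1} by $r$, we find $\partial_t(re^{2\lambda}\rho)+\partial_r(r\nu j)=-\nu e^{2\lambda}j$. Hence
\[
DU=-J,\qquad J(r)=\int_0^r\frac{u\,\nu U_r}{\xi}\,d\xi .
\]
Let $V=e^UZ=\int_0^re^Um_r\,d\xi$. Since $Dm=0$, an integration by parts gives
\[
V_t=e^Um_t+\int_0^re^U(U_tm_r-U_rm_t)\,d\xi=e^Um_t-\int_0^rJV_r\,d\xi .
\]
Thus $DV(R)=-\int_0^RJV_r\,dr$, and
\[
DZ(R)=e^{-U(R)}\Big(J(R)V(R)-\int_0^RJV_r\,dr\Big)=e^{-U(R)}\int_0^RVJ_r\,dr .
\]
This is \eqref{DZ}.
\end{proof}

The following monotonicity property is the key step.

\begin{lemma}\label{lem-key}
Let $A=1152$. If $e^{-\lambda(t,R)}\le1/1400$, then $D(Q+AZ)(t,R)\le0$.
\end{lemma}

\begin{proof}
Put $\omega=e^{-\lambda(R)}$. For $0\le r\le R$, let
\[
E(r)=e^{U(r)-U(R)},\qquad\tau(r)=1-\frac{2m(r)}R .
\]
Then $E$ is nondecreasing, $\tau$ decreases from $1$ to $\omega^2$, and $e^{-2\lambda}\le\tau$. From $U_r\ge m_r/(R-2m)$ and \eqref{nuU} we obtain
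\begin{equation}\label{E}
\frac{\nu(r)}{\nu(R)}\le E(r)\le\frac{\omega}{\sqrt{\tau(r)}} .
\end{equation}
It follows that
\[
\int_0^rE\,m_r\,d\xi\le\omega R\big(1-\sqrt{\tau(r)}\big)\le\omega R\big(1-\tau(r)\big)=2\omega m(r)\le\omega r .
\]
Therefore $0\le A\zeta\le A\omega\le5/6$ on $(0,R]$.

Choose $0<r_1<r_2<R$ with $\tau(r_1)=1/6$ and $\tau(r_2)=1/12$. On $[r_1,R]$ we have $e^{-2\lambda}\le1/6$, and
\[
-\tfrac5{12}(1+u)^2+A\zeta u=-\tfrac5{12}(1+u)^2+A\zeta(1+u)-A\zeta\le\tfrac35(A\zeta)^2-A\zeta\le-\tfrac12A\zeta .
\]
Lemma \ref{lem-D} and \eqref{nuU} now give
\begin{equation}\label{split}
D(Q+AZ)(R)\le6\int_0^{r_1}\nu U_r\,dr-\frac A2\int_{r_1}^R\zeta\,\nu U_r\,dr\le6\nu(r_1)-\frac A4\int_{r_2}^R\zeta\,\nu_r\,dr .
\end{equation}
For $r\in[r_2,R]$,
\[
\zeta(r)\ge\frac{E(r_1)}{R}\big(m(r_2)-m(r_1)\big)=\frac{E(r_1)}{24}.
\]
By \eqref{E}, we also have $\nu(r_2)\le\sqrt{12}\,\omega\,\nu(R)\le\nu(R)/2$ and $E(r_1)\nu(R)\ge\nu(r_1)$. The last integral in \eqref{split} is thus at least $\nu(r_1)/48$. Since $A=6\cdot192$, the right side of \eqref{split} is nonpositive.
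\end{proof}

\noindent{\bf Proof of Theorem \ref{thmA}:}
Let $K=4\cdot10^6+2/(1-\Gamma(\fin))$ and $G=Q+AZ-Km$. Since $Z_r\le m_r$ and $|j|\le\rho$,
\begin{equation}\label{Gr}
G_r\le\big(2e^{2\lambda}+4+A-K\big)m_r .
\end{equation}
As $G(t,0)=0$, this shows that $G(0,\cdot)\le0$. We claim that $G\le0$ for all $t\in[0,T)$.

Otherwise there are $t_1<T$ and $\ep>0$ such that $G-\ep t$ has a positive supremum on $[0,t_1]\times[0,\infty)$. The supremum is attained, because $G$ does not depend on $r$ for large $r$. Let $(t,R)$ be a maximum point, with $R$ minimal for this $t$. Then $t>0$, $R>0$, $G_r(t,R)=0$ and $G_t(t,R)\ge\ep$. Since $Dm=0$,
\begin{equation}\label{contr}
D(Q+AZ)(t,R)=DG(t,R)\ge\ep .
\end{equation}
By the minimality of $R$, there are radii $r<R$ arbitrarily close to $R$ with $G_r(t,r)>0$. From \eqref{Gr} and the continuity of $\lambda$ we infer
\[
e^{2\lambda(t,R)}\ge\tfrac12(K-4-A)\ge1400^2 .
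\]
Thus \eqref{contr} contradicts Lemma \ref{lem-key}, and the claim is proved.

Since $Z\ge0$ and $|j|\le\rho$, the left side of \eqref{red} is at most $Q+4m\le(K+4)m\le K_0m$. Finally, $1+L^2/|x|^2=(\vv+w)(\vv-w)$. By the Cauchy--Schwarz inequality, the left side of \eqref{bek} is at most
\[
\Big(\int_{|x|\le r}e^{2\lambda}(\rho+j)\,dx\Big)^{1/2}\Big(\int_{|x|\le r}(\rho-j)\,dx\Big)^{1/2}\le\sqrt{2K_0}\,m(t,r).
\]
This proves the theorem. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{corB}:}
The map $(t,v)\mapsto(-t,-v)$ preserves \eqref{EV} and changes the sign of $j$. Apply \eqref{red} forward from $t_1$ and backward from $t_2$, and add the results. With $K_\gamma=5\cdot10^6/(1-\gamma)$, we get for $t_1\le t\le t_2$
\[
R\lambda(R)=\int_0^R\frac{m_r}{1-2m/R}\,dr\le\int_0^Re^{2\lambda}m_r\,dr\le K_\gamma m(R)\le\tfrac12K_\gamma R .
\]
This is the asserted bound. \qed

\subsection{The stability of static solutions}

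We first recall the conservation laws. By \eqref{met}, $\cM(f(t))$ is constant. Both $f$ and $L$ are constant along the characteristics of the Vlasov equation. The characteristic flow transports the measure $e^\lambda dvdx$, because
\[
\partial_te^\lambda+\operatorname{div}_x\Big(e^\mu\frac v{\vv}\Big)-\operatorname{div}_v\Big(\big(e^\lambda\lambda_tw+e^\mu\mu_r\vv\big)\frac xr\Big)=0 .
\]
Hence, for every Borel function $\Psi\ge0$,
\begin{equation}\label{cons}
\iint e^{\lambda}\Psi(f,L)\,dvdx\quad\text{is independent of }t .
\end{equation}
In particular $\cC(f(t))$ is constant.

From now on $\kappa\in(0,\kappa_*)$ is fixed, and $f$ is a classical solution with $\Gamma(\fin)\le\gamma$ and $d(\fin,f_\kappa)\le\delta$, where $\delta>0$. All constants depend only on $\phi$, $\kappa$ and $\gamma$. We have $|m(0,r)-m_\kappa(r)|\le\delta$, and therefore $|e^{\lambda(0,r)}-e^{\lambda_\kappa(r)}|\le C\delta/r$. As $f_\kappa$ is bounded and compactly supported, it follows that
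\begin{equation}\label{init}
\big\|e^{\lambda(0)}\fin-e^{\lambda_\kappa}f_\kappa\big\|_{L^1}+\big\|e^{\lambda(0)}\Phi(\fin)-e^{\lambda_\kappa}\Phi(f_\kappa)\big\|_{L^1}\le C\delta .
\end{equation}

The constant in \eqref{bek} is large, whereas \eqref{class} requires a small one. The conservation of angular momentum closes this gap.

\begin{lemma}\label{lem-inv}
There are constants $\Lambda$ and $C$ such that $f(t)\in\mathcal B(\Lambda,C\delta)$ for all $t\in[0,T)$.
\end{lemma}

\begin{proof}
The set $\{|x|\le R,\ |v|\le R,\ L\le\ell\}$ has measure at most
\[
\int_{|x|\le R}2R\,\frac{\pi\ell^2}{|x|^2}\,dx=8\pi^2R^2\ell^2 .
\]
By \eqref{cons} and \eqref{init}, we conclude that $\iint_{L\le\ell}e^\lambda f\,dvdx\le C\ell^2+C\delta$ for all $t$ and all $\ell>0$. On $\{|x|\le r,\ L>\ell\}$, the square root in \eqref{bek} exceeds $\ell/r$. Hence, with $K_1=(10^7/(1-\gamma))^{1/2}$,
\[
\int_{|x|\le r}\int e^\lambda f\,dvdx\le\frac{K_1r}{\ell}\,m(t,r)+C\ell^2+C\delta .
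\]
Since $\chi(f)\le f$, the choice $\ell=K_1r/\ep$ gives \eqref{class}.
\end{proof}

Fix $\kappa<\kappa_1<\kappa_2<\kappa_*$. Let $r_*$ be given by Proposition \ref{prop-coer}, with $\Lambda$ from Lemma \ref{lem-inv}. Since $M'(\kappa)>0$, for small $\delta$ we have $\cM(\fin)=M(\kappa')$ with $|\kappa'-\kappa|\le C\delta$ and $\kappa'\le\kappa_1$. So each $f(t)$ satisfies \eqref{setting} with $\kappa'$ in place of $\kappa$.

\begin{proposition}\label{prop-boot}
If $\delta$ is small enough, then for all $t\in[0,T)$
\begin{equation}\label{boot}
r_{f(t)}^3+X(f(t))\le C\delta .
\end{equation}
Moreover, there is a constant $C_1$ such that the function $s$ associated with $f(t)$ satisfies
\begin{equation}\label{sclose}
|s(r)-\kappa|\le C\delta^{1/2}\min\{r,1\}^{-3/2}\qquad\text{for }r\ge(C_1\delta)^{1/3}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{Ns} and Lemma \ref{lem-dep}, $s\mapsto\cC(f_s)$ is $C^1$. Together with \eqref{cons} and \eqref{init}, this gives $|\cC(f_{\kappa'})-\cC(f(t))|\le C\delta$. Let
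\[
\mathcal I=\{t\in[0,T)\mid m(t,r)<m_{\kappa_2}(r)\text{ for all }r\ge r_*\}.
\]
The inequality is automatic for $r\ge R_{\kappa_2}$, so $\mathcal I$ is relatively open. By \eqref{nd}, $0\in\mathcal I$ when $\delta$ is small.

For $t\in\mathcal I$, Lemma \ref{lem-inv} and Proposition \ref{prop-coer} give \eqref{boot}. Lemma \ref{lem-label} with $\uk=\kappa_1$ and $a=r_*$ then shows that $s(r)\le\kappa_1+C\delta^{1/2}$ for $r\ge r_*$. For small $\delta$ we obtain
\[
m(t,r)\le m_{(\kappa_1+\kappa_2)/2}(r)<m_{\kappa_2}(r),\qquad r\ge r_*,\quad t\in\mathcal I .
\]
Hence $\mathcal I$ is also closed in $[0,T)$, and \eqref{boot} holds for all $t$.

For \eqref{sclose} we apply Lemma \ref{lem-label} with $\uk=\kappa/2$ and $a=\min\{r,1\}$. If $C_1$ is large and $\delta$ is small, then $a\ge r_{f(t)}$, the right side of \eqref{label} is at most $(\kappa/8)^2$, and $|\kappa'-\kappa|\le\kappa/8$. Thus $s(r)>\uk$, and \eqref{label} gives \eqref{sclose}.
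\end{proof}

We can now prove the main theorem.

\medskip
\noindent{\bf Proof of Theorem \ref{thmS}:}
Let $a=(C_1\delta)^{1/3}$. For $r\ge a$, \eqref{sclose} and \eqref{nd} give $|m(t,r)-m_\kappa(r)|\le C\delta^{1/2}$. For $r<a$, both masses are at most $m_{\kappa_2}(a)\le C\delta$. Letting $\delta$ decrease to $d(\fin,f_\kappa)$, we get the second inequality in \eqref{stab}.

Suppose that the first inequality fails for some $\ep>0$ and arbitrarily small $\delta$. Then there are classical solutions $f^i$ and times $t_i$ such that $\Gamma(f^i(0))\le\gamma$ and $d(f^i(0),f_\kappa)\to0$, while $F_i=f^i(t_i)$ satisfies $d(F_i,f_\kappa)>\ep$.

By Proposition \ref{prop-boot}, $r_{F_i}\to0$, $X(F_i)\to0$, and $\eta_{F_i}\to1-e^{-z_\kappa}\vv$ at every point with $x\ne0$. Along a subsequence, $Y(F_i,\eta_{F_i})\to0$ almost everywhere. The function $\Phi$ is superlinear, and $Y(f,\eta)$ is continuous and vanishes only for $f=\phi(\eta)$. Therefore $F_i\to f_\kappa$ almost everywhere. By the first part of the proof, $\lambda_{F_i}\to\lambda_\kappa$ pointwise on $(0,\infty)$.

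The conservation laws and \eqref{init} give
\[
\iint\vv F_i\to\iint\vv f_\kappa,\qquad\iint e^{\lambda_{F_i}}\Phi(F_i)\to\iint e^{\lambda_\kappa}\Phi(f_\kappa).
\]
By Scheff\'e's lemma, both integrands converge in $L^1(\R^6)$. The factors $e^{-\lambda_{F_i}}$ are bounded by $1$ and converge pointwise, so $\Phi(F_i)\to\Phi(f_\kappa)$ in $L^1(\R^6)$ as well. Hence $d(F_i,f_\kappa)\to0$, a contradiction. \qed

\end{document}
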